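\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}

\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\ab{\mathfrak{a}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\I{\operatorname{I}}
\def\e{\operatorname{e}}
\def\dbar{\bar\partial}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ad}{\operatorname{ad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

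\title[Non-invariant complex structures on solvmanifolds]{Complex structures on torus bundles and the canonical bundle of non-invariant complex solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every oriented affine torus bundle of even rank at least four over a closed oriented surface admits a complex structure, whatever its monodromy and Euler class. This solves Yau's existence problem for these manifolds, and it produces nilmanifolds that are complex although they have no invariant complex structure. All almost abelian nilmanifolds of even dimension at least six are complex, and so are all six-dimensional nilmanifolds in 32 of the 34 classes; invariant structures exist in only 18. We also prove a stable version over any projective base. It shows that every solvmanifold with metabelian fundamental group becomes complex after multiplication by a torus. On a nilmanifold, a complex structure of our type has torsion canonical bundle exactly when it is equivalent to an invariant one. All the structures we construct have branched double covers with trivial canonical bundle.
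\end{abstract}

\maketitle

\section{Introduction}

Yau asked whether every compact almost complex manifold of real dimension at least six admits a complex structure \cite{Ya}. Even-dimensional solvmanifolds $\Gamma\backslash G$ are natural test cases, since they are parallelizable. Most of what is known about them concerns \emph{invariant} complex structures, those induced by left invariant ones on $G$. On a nilmanifold such a structure has trivial canonical bundle, by a theorem of Barberis, Dotti and Verbitsky \cite{BDV}. Andrada and Tolcachier \cite{AT} studied the solvable case. They found that the canonical bundle of an invariant structure can be trivial without having an invariant trivializing section.

Here we drop the invariance of the complex structure itself. The following is known.
\begin{itemize}
\item In dimension four nothing is gained: a solvmanifold that admits a complex structure admits an invariant one, for a suitable presentation \cite{Ha1}. The four-dimensional filiform nilmanifolds have no complex structure \cite{FGG}.
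\item In dimension six there are non-invariant structures on the torus \cite{Bl,So,Ca} and on the Nakamura manifold \cite{Ha2}. Both manifolds also carry invariant structures.
\item Small deformations of an invariant structure on a nilmanifold are again invariant. This follows from \cite{Ro} and the recent computation of Dolbeault cohomology in \cite{HST}.
\item Exactly 18 of the 34 real nilpotent Lie algebras of dimension six have a complex structure \cite{Sa}. All 34 have generalized complex structures \cite{CG}.
\end{itemize}
To our knowledge, no nilmanifold without invariant complex structures was known to be complex. We begin with one, in which the period matrix is obtained by evaluating theta functions at a matrix.

\begin{example}\label{ex:motivation}
For $j=0,1$ let $\theta_j(z)=\sum_{m\equiv j\ (2)}\exp(-\pi m^2/2+2\pi i mz)$. These functions have no common zero, and
\[ \theta_j(z+1)=\theta_j(z),\qquad \theta_j(z+i)=\e^{2\pi-4\pi iz}\theta_j(z). \]
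Regard the real linear maps $S_0(a,b)=(a,b)$ and $S_1(a,b)=(-\bar b,\bar a)$ from $\R^4=\C^2$ to $\C^2$ as complex $2\times4$ matrices. For a real $4\times 4$ matrix $D$ put
\[ \Pi(z)=S_0\,\theta_0\Big(z\I+\frac{D}{4\pi i}\Big)+S_1\,\theta_1\Big(z\I+\frac{D}{4\pi i}\Big). \]
Then $\Pi(z+1)=\Pi(z)$ and $\Pi(z+i)=\e^{2\pi-4\pi iz}\Pi(z)\e^{-D}$. If $D=0$, the map $\Pi(z):\R^4\to\C^2$ is bijective, because $S_0v$ and $S_1v$ are independent over $\C$ for $v\ne0$. For small $D$ it remains bijective on the unit square, and hence for every $z$.

Let $D$ be a small nonzero multiple of the nilpotent Jordan block of size four. Then $\e^D$ is conjugate to an integer unipotent matrix, so it preserves a lattice $\Lambda\subset\R^4$. Consider the quotient of $\C\times\C^2$ by the biholomorphisms that send $(z,w)$ to
\[ (z,w+\Pi(z)\lambda)\quad(\lambda\in\Lambda),\qquad (z+1,w),\qquad (z+i,\e^{2\pi-4\pi iz}w). \]
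In the real coordinates given by $w=\Pi(z)v$, they send $(z,v)$ to $(z,v+\lambda)$, $(z+1,v)$ and $(z+i,\e^Dv)$. The quotient is therefore a compact complex threefold diffeomorphic to a nilmanifold with Lie algebra $\R\oplus(\R\ltimes_D\R^4)$. This Lie algebra has no complex structure \cite{Sa}.
\end{example}

For $D=0$ this is the Blanchard--Sommese structure on $T^6$. The example relies on the fact that a unipotent matrix can be conjugated close to the identity. Our main result, Theorem \ref{thm:main}, needs no assumption on the monodromy:

\smallskip
\emph{Every oriented affine torus bundle of even rank at least four over a closed oriented surface admits infinitely many complex structures.}
\smallskip

It is proved in \S\ref{S:surfaces}. We start from a family of complex tori that oscillates rapidly along the base, and we use the oscillation to absorb its failure to be holomorphic. It follows that all almost abelian nilmanifolds of even dimension at least six are complex (Corollary \ref{cor:solv}). So are all six-dimensional nilmanifolds outside two classes (Theorem \ref{thm:six}).

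That holomorphic maps become flexible when many small spheres are added is an idea going back to Taubes and Donaldson; see \cite{Do,Go}, and \cite{GHS} for combs in algebraic geometry. Our argument replaces gluing by weak convergence. Torus fibrations over $\mathbb P^1$ with singular fibres also underlie the recent complex structures on $S^6$ due to Alp\"oge and Claude; see \cite{En,Vi}. We do not use those results.

In \S\ref{S:projective} the base is any projective manifold, and we allow a trivial torus factor (Theorem \ref{thm:stable}). We deduce that \emph{every solvmanifold with metabelian fundamental group becomes complex after multiplication by a torus} (Corollary \ref{cor:metabelian}). This includes all nilmanifolds of step at most three.

In \S\ref{S:obstruction} we prove a converse to the theorem of \cite{BDV} for the fibred structures considered here: on a nilmanifold, the canonical bundle is holomorphically torsion only if the structure is equivalent to an invariant one (Theorem \ref{thm:canonical}). We also show why our method misses two six-dimensional classes. Yau's problem remains open for them. Finally, in \S\ref{S:CY} we pass to branched double covers and obtain manifolds with trivial canonical bundle and arbitrary monodromy.

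\section{Preliminaries}

An \emph{affine torus bundle of rank $r$} is a smooth fibre bundle $p:M\to B$ with fibre $T^r$ and structure group $\GL(r,\Z)\ltimes T^r$. Its linear part is a local system $\Lambda$ with fibre $\Z^r$. We write
\[ V=\Lambda\otimes\R,\qquad E=\Lambda\otimes\C \]
for the associated flat vector bundles, and we call the torus bundle \emph{oriented} if $V$ is. The manifold $M$ is a torsor under $V/\Lambda$. Such torsors are classified by their \emph{Euler class}
\[ e\in H^1(B,\mathcal C^\infty(V/\Lambda))\cong H^2(B,\Lambda). \]
When $B$ is a complex manifold, the flat connection makes $E$ a holomorphic bundle.

\begin{definition}
Let $B$ be a complex manifold. A complex structure on $M$ is \emph{fibred} if $p$ is holomorphic and translations by local flat sections of $V$ are holomorphic. A \emph{period map} is an isomorphism of real vector bundles $\Pi:V\to W$ onto a holomorphic vector bundle which takes local flat sections to holomorphic sections.
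\end{definition}

A period map extends to a holomorphic surjection $E\to W$. Thus giving a period map is the same as giving a holomorphic subbundle $F\subset E$ with $E=V\oplus F$ as real bundles, and $W=E/F$. The next statement is classical.

\begin{proposition}\label{prop:period}
A fibred complex structure determines a period map $\Pi:V\to W$, and
\begin{equation}\label{eq:K}
K_M=p^*\big(K_B\otimes(\det W)^{-1}\big).
\end{equation}
Conversely, a period map comes from a fibred complex structure on $M$ if the image of $e$ in $H^2(B,W)$ vanishes.
\end{proposition}

\begin{proof}
For a fibred structure, flat sections of $V$ define holomorphic vertical vector fields. They give a holomorphic surjection from $p^*E$ onto the vertical tangent bundle. Its kernel is invariant under translations, so it has the form $p^*F$. Hence the vertical tangent bundle is $p^*W$, and \eqref{eq:K} follows.

Conversely, a period map makes $W/\Pi(\Lambda)$ a holomorphic family of complex tori, and there is an exact sequence of sheaves
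\[ 0\to\Lambda\to\mathcal O(W)\to\mathcal O(W/\Pi(\Lambda))\to0 . \]
By hypothesis $e$ lifts to $H^1(B,\mathcal O(W/\Pi(\Lambda)))$. The lift defines a holomorphic torsor with Euler class $e$, whose underlying smooth torsor is $M$.
\end{proof}

\subsection{Solvmanifolds}
By a \emph{solvmanifold} we mean a quotient $\Gamma\backslash G$ of a simply connected solvable Lie group by a lattice. It is a \emph{nilmanifold} if $G$ is nilpotent. We use the results of Malcev and Mostow on lattices as presented in \cite[Chapters II and III]{Ra}. In particular, if $N$ is the nilradical of $G$, then $\Gamma\cap N$ is a lattice in $N$ and $\Gamma N\backslash G$ is a torus.

Let $A\subset G$ be a connected abelian subgroup, normalized by $\Gamma$, in which $\Gamma\cap A$ is a lattice. Then
\begin{equation}\label{eq:fibration}
p:\Gamma\backslash G\to B=\Gamma A\backslash G
\end{equation}
is an affine torus bundle, whose monodromy is the action of $\Gamma$ on $\Gamma\cap A$ by conjugation. If $A\supset[G,G]$, then $B$ is a torus. In that case left invariant vector fields identify $V$ with $B\times\ab$, and the flat connection is
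\begin{equation}\label{eq:nabla}
\nabla_Xv=Xv+[X,v],\qquad X\in\g,\quad v:B\to\ab .
\end{equation}

\begin{lemma}\label{lem:eta}
Let $\Gamma\backslash G$ be a nilmanifold, let $Z\subset\g^*$ be the space of closed $1$-forms, and put
\[ R=\{\eta\in\textstyle\bigwedge^2Z\mid \eta\wedge d\xi=0\text{ for all }\xi\in\g^*\}. \]
Then $R$ is rational with respect to $\Gamma$. If it contains a nonzero rational decomposable form, then $\Gamma\backslash G$ is an oriented affine torus bundle over $T^2$.
\end{lemma}

\begin{proof}
The equations defining $R$ are linear and rational. Write the given form as $\alpha\wedge\beta$ with $\alpha,\beta\in Z$ rational. Then $\ab=\Ker\alpha\cap\Ker\beta$ is a rational ideal of codimension two containing $[\g,\g]$. Every $d\xi$ vanishes on $\ab$, so $\ab$ is abelian. Now apply \eqref{eq:fibration}.
\end{proof}

\begin{lemma}\label{lem:metabelian}
If $[\Gamma,\Gamma]$ is abelian, the solvmanifold $\Gamma\backslash G$ is an affine torus bundle over a torus, and $V$ is stably trivial as a real vector bundle.
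\end{lemma}

\begin{proof}
Let $A\subset N$ be the Malcev closure of $[\Gamma,\Gamma]$. It is abelian, and $\Gamma\cap A$ is a lattice in it. It is normalized by $\Gamma$, and so also by $N$, the Malcev closure of $\Gamma\cap N$. The group $\Gamma$ centralizes the image of $\Gamma\cap N$ in $N/A$, which is a lattice. Hence $N/A$ is abelian and $\Gamma$ acts trivially on it. The base $B$ of \eqref{eq:fibration} is therefore a principal torus bundle over the torus $\Gamma N\backslash G$. Its fundamental group $\Gamma/(\Gamma\cap A)$ is abelian, so this bundle is trivial and $B$ is a torus.

Let $\operatorname{gr}\n$ be the sum of the quotients of the lower central series of $\n$. As $\Gamma$-modules, $\operatorname{gr}\n$ and $\ab\oplus\n/\ab$ have the same composition factors. They therefore define isomorphic smooth vector bundles on $B$. The first bundle is trivial, because the representation on $\operatorname{gr}\n$ extends to $G/N$. The second is the sum of $V$ and a trivial bundle.
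\end{proof}

\section{Complex structures on torus bundles over surfaces}\label{S:surfaces}

In this section $C$ is a compact Riemann surface with a fixed Hermitian metric. Since $H^2(C,W)=0$, we only have to find a period map. We do this with two lemmas.

For a subbundle $F$ of a Hermitian bundle $E$, let $P_F$ be the orthogonal projection of $\End E$ onto the subbundle of endomorphisms that preserve $F$. We use the Hilbert--Schmidt norm on $\End E$. A single $P_F$ is not invertible, but a weak limit of such projections can be.

Given a holomorphic bundle $U$ of rank $k$ and a line $\ell\subset U_x$, put
\[ F(\ell)=\ell\oplus\Ann(\ell)\subset U_x\oplus U_x^* . \]
This subspace has dimension $k$ and depends holomorphically on $\ell$.

\begin{lemma}\label{lem:oscillation}
Let $k\geq2$, and let $L$ be a holomorphic line bundle on $C$ with two sections $s_0,s_1\not\equiv0$ that have no common zero. Put $U=\mathcal O^{k-1}\oplus L$, and give $U\oplus U^*$ a Hermitian metric. There are holomorphic line subbundles $\ell_n\subset U$ such that the bundles $F_n=F(\ell_n)$ satisfy:
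\begin{enumerate}
\item[(i)] $\deg F_n\to-\infty$;
\item[(ii)] $P_{F_n}$ converges weakly-$*$ in $L^\infty$ to a continuous field $P$ of positive definite operators.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in C$ and $\zeta\in\C$, let $\ell(x,\zeta)\subset U_x$ be the line spanned by
\[ \sigma(x,\zeta)=\big(1,\zeta,\dots,\zeta^{k-2},\ s_0(x)\zeta^{k-1}+s_1(x)\zeta^k\big). \]
For fixed $x$ these lines span $U_x$, so their annihilators have zero intersection. Since $k\geq2$, the lines themselves also have zero intersection. Thus
\begin{equation}\label{eq:cap}
\bigcap_{\zeta\in\C}F(\ell(x,\zeta))=0 .
\end{equation}
The projection $P(x,\zeta)$ associated with $F(\ell(x,\zeta))$ is bounded and continuous on $C\times\C$.

Let $\wp$ be the Weierstrass function of $\Z+i\Z$, and let $R_n$ be the rational function with $R_n(\wp(z))=\wp(nz)$. Choose a nonconstant meromorphic function $\phi$ on $C$ and put $\phi_n=R_n\circ\phi$. Let $\ell_n$ be the line subbundle spanned by the meromorphic section $\sigma(x,\phi_n(x))$.

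Outside a finite set, $C$ is covered by coordinate discs on which $\phi=\wp(z)$, and so $\phi_n=\wp(nz)$. In particular the number of distinct poles of $\phi_n$ tends to infinity. The section spanning $\ell_n$ has no zeros, and it has a pole at each pole of $\phi_n$ where $s_1\neq0$. Hence $\deg\ell_n\to-\infty$. Since $\deg F_n=2\deg\ell_n-\deg U$, this proves (i).

On each of these discs $P_{F_n}(z)=P(z,\wp(nz))$ almost everywhere. The function $P(z,\wp(w))$ is bounded, periodic in $w$, and continuous for $w\notin\Z+i\Z$. By the Riemann--Lebesgue lemma, $P_{F_n}$ converges weakly-$*$ to
\[ P(x)=\int_{[0,1]^2}P\big(x,\wp(w_1+iw_2)\big)\,dw_1\,dw_2 . \]
This holds on all of $C$, since the discs cover a set of full measure. The limit is continuous by dominated convergence, and it is positive semidefinite.

Suppose that $\langle P(x)T,T\rangle=0$. Then $P(x,\zeta)T=0$ for all $\zeta$. If an endomorphism $T$ is orthogonal to all those that preserve a subspace $F$, then the image of $T^*$ lies in $F$. By \eqref{eq:cap} we get $T=0$, which proves (ii).
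\end{proof}

The second lemma says that such subbundles survive an arbitrary change of holomorphic structure.

\begin{lemma}\label{lem:correction}
Let $\dbar$ and $\dbar_0$ be two holomorphic structures on a Hermitian bundle $E\to C$. Let $F_n$ be $\dbar_0$-holomorphic subbundles that satisfy condition \textup{(ii)} of Lemma \ref{lem:oscillation}, and let $\delta>0$. For all large $n$ there is a continuous section $u_n$ of $\End E$, with $\|u_n\|_\infty\le\delta$, such that $(\I+u_n)F_n$ is a $\dbar$-holomorphic subbundle.
\end{lemma}

\begin{proof}
Write $\dbar_0=\dbar+a$, where $a$ is a smooth $(0,1)$-form with values in $\End E$. Let $\mathcal H$ be the finite-dimensional space of $\dbar$-harmonic forms of this type, and let $H$ be the orthogonal projection onto it. Every $(0,1)$-form on a curve is $\dbar$-closed. Hodge theory and elliptic regularity therefore give a bounded operator $\mathcal G$, from $(0,1)$-forms of class $L^4$ to sections of class $W^{1,4}$, with
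\[ \dbar\mathcal G=\I-H,\qquad \mathcal GH=0 . \]
The embedding $W^{1,4}\subset C^0$ is compact. Fix $c>0$ such that $\|\mathcal G\alpha\|_{W^{1,4}}$, $\|\mathcal G\alpha\|_\infty$ and $\|H\alpha\|_\infty$ are all at most $c\|\alpha\|_\infty$. We may assume that $\delta<1$ and $c\delta<1/2$.

For $t\in\mathcal H$ with $\|t\|_\infty\le\delta$, define
\[ b_{n,t}=a+P_{F_n}P^{-1}(t-a). \]
These forms have three properties:
\begin{enumerate}
\item[(a)] $\dbar+b_{n,t}$ preserves $F_n$, because $\dbar_0$ and $P_{F_n}P^{-1}(t-a)$ both do;
\item[(b)] $\|b_{n,t}\|_\infty\le\beta$, with $\beta$ independent of $n$ and $t$;
\item[(c)] $b_{n,t}\to t$ weakly-$*$ as $n\to\infty$.
\end{enumerate}

Consider the set
\[ \mathcal K=\big\{(u,t)\ \big|\ \|u\|_\infty\le\delta,\ \ \|u\|_{W^{1,4}}\le2c\beta,\ \ \|t\|_\infty\le\delta\big\}. \]
It is convex and compact in $C^0(C,\End E)\times\mathcal H$. On it define
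\[ \Phi_n(u,t)=\Big(\mathcal G\big((\I+u)b_{n,t}\big),\ \ t-H\big((\I+u)b_{n,t}\big)\Big). \]
The maps $\Phi_n$ are Lipschitz for the supremum norm, with a constant independent of $n$. By (c) and the compactness of $\mathcal G:L^4\to C^0$, they converge pointwise to
\[ \Phi(u,t)=\big(\mathcal G(t+ut),\ t-H(t+ut)\big)=\big(\mathcal G(ut),\,-H(ut)\big). \]
The convergence is thus uniform on $\mathcal K$. Both components of $\Phi$ have supremum norm at most $c\delta^2<\delta/2$. By (b), the first component of $\Phi_n$ has $W^{1,4}$ norm at most $2c\beta$. Hence $\Phi_n(\mathcal K)\subset\mathcal K$ for large $n$, and Schauder's theorem gives a fixed point $(u,t)$.

Put $h=\I+u$ and $b=b_{n,t}$. The fixed point equations are $H(hb)=0$ and $u=\mathcal G(hb)$, and they give $\dbar h=hb$. For a smooth local section $s$ of $F_n$ we obtain
\[ \dbar(hs)=h(\dbar+b)s, \]
which takes values in $hF_n$ by (a). So $\dbar$ preserves the $W^{1,4}$ subbundle $hF_n$. In a local holomorphic frame of $E$, write $hF_n$ as the graph of a matrix function $\varphi$. Invariance under $\dbar$ means that $\dbar\varphi=0$ weakly, so $\varphi$ is holomorphic by Weyl's lemma.
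\end{proof}

\begin{theorem}\label{thm:main}
Let $M$ be an oriented affine torus bundle of rank $2k\geq4$ over a compact Riemann surface $C$. Then $M$ admits fibred complex structures with $\deg W$ arbitrarily large. In particular, $M$ carries infinitely many pairwise non-biholomorphic complex structures.
\end{theorem}

\begin{proof}
Oriented real vector bundles of rank at least three on $C$ are classified by their rank and $w_2$. Choose $L$ as in Lemma \ref{lem:oscillation} with $\deg L\equiv w_2(V)\pmod 2$. Then $V$ is isomorphic to the real bundle underlying $U=\mathcal O^{k-1}\oplus L$. A Hermitian metric on $U$ gives smooth identifications
\[ E=U\oplus U^*,\qquad V=\{(v,\langle\,\cdot\,,v\rangle)\mid v\in U\}. \]
If $v\in\ell$ and $\langle\,\cdot\,,v\rangle$ annihilates $\ell$, then $v=0$. So $F(\ell)\cap V=0$ for every line $\ell$ in $U$. The space of these lines is compact. Hence there is $\delta\in(0,1)$ such that $(\I+u)F(\ell)\cap V=0$ for all $\ell$ and all $u$ with $|u|\le\delta$.

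Let $\dbar_0$ be the holomorphic structure of $U\oplus U^*$, and let $\dbar$ be the one given by the flat connection. Lemmas \ref{lem:oscillation} and \ref{lem:correction} provide $\dbar$-holomorphic subbundles $F=(\I+u_n)F_n$ of rank $k$ with $F\cap V=0$. Each defines a period map, and $\deg W=-\deg F_n\to\infty$. Since $H^2(C,W)=0$, Proposition \ref{prop:period} gives fibred complex structures on $M$. By \eqref{eq:K} and Riemann--Roch, $h^0(M,K_M^{-1})=h^0(C,\det W\otimes K_C^{-1})$ is unbounded.
\end{proof}

\begin{remark}
The bound on the rank is sharp. A four-dimensional filiform nilmanifold is an oriented $T^2$-bundle over $T^2$, and it has no complex structure \cite{FGG}. By the theorem, its product with $T^2$ has one.
\end{remark}

\subsection{Examples among solvmanifolds}
A Lie algebra is \emph{almost abelian} if it has an abelian ideal of codimension one.

\begin{corollary}\label{cor:solv}
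The following manifolds admit complex structures whenever their dimension is even and at least six:
\begin{enumerate}
\item[(i)] solvmanifolds whose nilradical is abelian of codimension two;
\item[(ii)] products of two mapping tori of matrices in $\SL(a,\Z)$ and $\SL(b,\Z)$;
\item[(iii)] nilmanifolds with almost abelian Lie algebra.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to see that each is an oriented affine torus bundle over $T^2$. For (i) take $A=N$ in \eqref{eq:fibration}, and (ii) is clear. In (iii), the closed $1$-forms $\alpha$ with $\alpha\wedge d\g^*=0$ form a nonzero rational subspace. Choose a rational $\alpha\neq0$ in it. As $\dim Z\geq2$, there is a rational $\beta\in Z$ independent of $\alpha$. Apply Lemma \ref{lem:eta} to $\alpha\wedge\beta$.
\end{proof}

\begin{example}
The filiform Lie algebra with brackets $[e_1,e_j]=e_{j+1}$, $2\le j<2m$, is almost abelian. It has no complex structure \cite{GR}. For $m\geq3$ all its nilmanifolds are nevertheless complex.
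\end{example}

We describe a Lie algebra by the list $(de^1,\dots,de^6)$ as in \cite{Sa}, writing $ij$ for $e^i\wedge e^j$. Put
\[ \g_1=(0,0,12,13,14,34+52),\qquad \g_2=(0,0,12,13,14+23,34+52). \]

\begin{theorem}\label{thm:six}
Every six-dimensional nilmanifold whose Lie algebra is not isomorphic to $\g_1$ or $\g_2$ admits a complex structure.
\end{theorem}

\begin{proof}
By \cite{Sa}, the nilpotent Lie algebras of dimension six without a complex structure are $\g_1$, $\g_2$ and the following fourteen. The last column gives an element of the space $R$ of Lemma \ref{lem:eta}.
\[
\begin{array}{ll|c}
(0,0,12,13,14,15)&(0,0,0,12,14,15)&\\
(0,0,12,13,14,23+15)&(0,0,0,12,14,15+23)&\\
(0,0,12,13,14+23,24+15)&(0,0,0,12,14,15+24)&e^1\wedge e^2\\
(0,0,12,13,23,14)&(0,0,0,12,14,15+23+24)&\\
(0,0,12,13,23,14-25)&(0,0,0,0,12,15)&\\ \hline
(0,0,0,12,13,14+35)&(0,0,0,12,14-23,15+34)&e^1\wedge e^3\\
(0,0,0,12,23,14+35)&(0,0,0,0,12,15+34)&
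\end{array}
\]
So $R\neq0$, and for any lattice $R$ contains a rational form $\eta\neq0$. If $\dim Z\le3$, then $\eta$ is decomposable. In the two cases with $\dim Z=4$, the terms containing $e^5$ in the equation $\eta\wedge de^6=0$ give $\eta\wedge e^1=0$, so $\eta$ is again decomposable. Lemma \ref{lem:eta} and Theorem \ref{thm:main} finish the proof.
\end{proof}

\section{Torus bundles over projective manifolds}\label{S:projective}

Over a base of higher dimension, the forms $b_{n,t}$ would have to satisfy an integrability condition, and the Euler class gives a further obstruction. We overcome both difficulties by enlarging the fibre.

Let $B\subset\mathbb P^m$ be a projective manifold, with homogeneous coordinates $x_0,\dots,x_m$, and let $L=\mathcal O_B(1)$. For $d\geq1$ let $s=(s_1,\dots,s_h)$ be the list of all $h=(m+1)^d$ ordered products $x_{i_1}\cdots x_{i_d}$. Then $|s|^2=|x|^{2d}$.

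\begin{lemma}\label{lem:approx}
Let $f$ be a continuous section of a holomorphic Hermitian bundle $E'$ on $B$, and let $\varepsilon>0$. For all large $d$ there are $\sigma_j\in H^0(B,E'\otimes L^d)$ such that
\[ \Big\|f-\sum_{j=1}^h\frac{\sigma_j\,\bar s_j}{|s|^2}\Big\|_\infty<\varepsilon . \]
\end{lemma}

\begin{proof}
Let $\mathcal A_d$ be the space of sums of this form. Multiplication by $x_a\bar x_b/|x|^2$ maps $\mathcal A_d$ to $\mathcal A_{d+1}$. Summing over $a=b$ shows that $\mathcal A_d\subset\mathcal A_{d+1}$. By the Stone--Weierstrass theorem these multipliers generate a dense subalgebra of $C^0(B)$, so the closure of $\bigcup_d\mathcal A_d$ is a $C^0(B)$-module. It spans every fibre, because $E'\otimes L^d$ is globally generated for large $d$. By a partition of unity, it contains every continuous section.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $M$ be an affine torus bundle over a projective manifold $B$, and assume that $V$ is stably trivial as a real vector bundle. Then $M\times T^l$ admits a fibred complex structure for every large $l$ such that $\dim M+l$ is even. The structure can be chosen with $\det W\otimes K_B^{-1}$ very ample.
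\end{theorem}

\begin{proof}
It is enough to find one value of $l$, since we can then multiply by elliptic curves. After multiplying $M$ by a torus, we may assume that $V$ has rank $r\geq1$ and that $V^*$ has a smooth frame $f_1,\dots,f_r$. Apply Lemma \ref{lem:approx} to the $f_\alpha$, viewed as sections of $E^*$. For large $d$ we obtain holomorphic maps $\sigma_{\alpha j}:E\to L^d$ such that the real linear forms
\begin{equation}\label{eq:frame}
v\longmapsto\operatorname{Re}\sum_{j=1}^h\frac{\sigma_{\alpha j}(v)\,\bar s_j}{|s|^2},\qquad 1\le\alpha\le r,
\end{equation}
still form a frame of $V^*$. We also take $d$ so large that $H^2(B,L^d)=0$.

The vector $s$ spans a subbundle $L^{-d}\subset\mathcal O^h$. Let $Q$ be the quotient, and put $W_0=L^d\oplus Q$. Define a period map of Blanchard type by
\[ \Pi_0:B\times\C^h\to W_0,\qquad \Pi_0(u)=\Big(\sum_i\bar u_is_i,\ \ u\bmod s\Big). \]
This map is real linear, and it takes constant vectors to holomorphic sections. It is injective, since $\Pi_0(\lambda s)=(\bar\lambda|s|^2,0)$, and so it is bijective. Moreover,
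\begin{equation}\label{eq:inverse}
\Pi_0^{-1}(\sigma,0)=\bar\sigma\,s/|s|^2 .
\end{equation}

Let $Y$ be the real vector space of $r$-tuples $(u_1,\dots,u_r)$ of complex $h\times h$ matrices. Applying $\Pi_0$ to every column gives a period map
\[ \Pi_1:B\times Y\to W:=W_0^{\oplus rh}. \]
Define $\tau:Y\to\R^r$ by $\tau_\alpha=\operatorname{Re}\operatorname{Tr}u_\alpha$, and put $Y_0=\Ker\tau$. Define also
\[ \Sigma:V\to W,\qquad \Sigma(v)=\big((\sigma_{\alpha j}(v),0)\big)_{\alpha,j}. \]
By \eqref{eq:inverse}, the $j$-th column of the $\alpha$-th matrix of $\Pi_1^{-1}\Sigma(v)$ is $\overline{\sigma_{\alpha j}(v)}\,s/|s|^2$. The components of $\tau\Pi_1^{-1}\Sigma$ are therefore the forms \eqref{eq:frame}. It follows that
\[ \Pi:V\oplus(B\times Y_0)\to W,\qquad \Pi(v,y)=\Sigma(v)+\Pi_1(y), \]
is an isomorphism of real bundles. It takes flat sections to holomorphic sections. After choosing a lattice in $Y_0$, it is a period map for $M\times T^l$, where $l=\dim Y_0$.

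The Euler class of $M\times T^l$ is $(e,0)$. Since $\Sigma$ takes values in the summands $L^d$, the image of this class in $H^2(B,W)$ lies in $H^2(B,L^d)^{\oplus rh}=0$. So Proposition \ref{prop:period} applies. Finally $\det W=L^{2drh}$, which gives the last assertion for large $d$.
\end{proof}

\begin{corollary}\label{cor:metabelian}
Let $M$ be a solvmanifold with metabelian fundamental group, for instance a nilmanifold of step at most three. Then $M\times T^l$ admits a complex structure for every large $l$ such that $\dim M+l$ is even.
\end{corollary}

\begin{proof}
Use Lemma \ref{lem:metabelian}. If the base torus has odd dimension, multiply both it and $M$ by a circle. Make the base a product of elliptic curves and apply Theorem \ref{thm:stable}.
\end{proof}

\section{The canonical bundle as an obstruction to invariance}\label{S:obstruction}

Let $M=\Gamma\backslash G$ be a nilmanifold, and let $\ab\supset[\g,\g]$ be a rational abelian ideal. Suppose that the base $B$ of \eqref{eq:fibration} is given a translation invariant complex structure. We show that, among the fibred structures on $M$, the canonical bundle singles out the invariant ones. For a related result on the six-torus see \cite{COP}.

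\begin{lemma}\label{lem:fourier}
Consider a trivial smooth bundle on a complex torus, with holomorphic structure $\dbar+\sum_jD_j\,d\bar z_j$, where the $D_j$ are commuting constant nilpotent matrices. Then holomorphic sections are constant, and closed $(0,1)$-forms with mean zero are exact.
\end{lemma}

\begin{proof}
On each Fourier mode, the Dolbeault complex is the Koszul complex of commuting operators $\lambda_j+D_j$ with $\lambda_j\in\C$. On the nonzero modes, $\max_j|\lambda_j|$ is bounded away from zero. So one of these operators is invertible, with a uniformly bounded inverse. The inverses give a contracting homotopy on smooth forms with mean zero.
\end{proof}

\begin{theorem}\label{theorem:canonical}\label{thm:canonical}
For a fibred complex structure $J$ on the nilmanifold $M$, the following are equivalent:
\begin{enumerate}
\item[(i)] $K_M$ is holomorphically trivial;
\item[(ii)] some positive power of $K_M$ has a nonzero holomorphic section;
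\item[(iii)] translation by a smooth section of $V$ takes an invariant complex structure to $J$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication (iii)$\Rightarrow$(i) is the theorem of \cite{BDV}, and (i)$\Rightarrow$(ii) is clear. Assume (ii).

Choose $X_j\in\g_\C$ projecting to $\partial/\partial\bar z_j$. By \eqref{eq:nabla}, the bundle $E=B\times\ab_\C$ is as in Lemma \ref{lem:fourier}, with $D_j=\ad X_j$. So is $\bigwedge^kE$, where $k$ is the rank of $W$. In particular $\bigwedge^kE$ has a filtration whose quotients are trivial line bundles. It maps onto $\det W$, so $\det W$ has a nonzero section. By (ii) and \eqref{eq:K}, a negative power of $\det W$ has one too. Thus $\det W$ is trivial, and so is $\det F$. A trivializing section of $\det F$ is a holomorphic section of $\bigwedge^kE$, and hence constant. Therefore $F$ is a fixed subspace of $\ab_\C$, preserved by the $D_j$, and $W=B\times\ab_\C/F$ is also as in Lemma \ref{lem:fourier}.

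The $(0,1)$-tangent bundle of $J$ is spanned by $F$ and by vector fields $X_j+\mu_j$, where $\mu_j:B\to\ab_\C$ is well defined modulo $F$. Put $\mu=\sum\mu_j\,d\bar z_j$, a $(0,1)$-form with values in $W$. Integrability of $J$ means that
\[ [X_i,X_j]+\nabla_{X_i}\mu_j-\nabla_{X_j}\mu_i\equiv0\pmod F . \]
These equations are affine with constant coefficients, so the mean $\mu_0$ of $\mu$ also solves them. It defines an invariant complex structure $J_0$. By Lemma \ref{lem:fourier}, $\mu-\mu_0=\dbar u$ for a smooth section $u$ of $W\cong V$. In the left invariant trivialization, the differential of the translation $g\mapsto g\exp u$ is $X\mapsto X+\nabla_Xu$. This translation therefore takes $J_0$ to $J$.
\end{proof}

In particular, all fibred structures on the fourteen classes in the proof of Theorem \ref{thm:six} have Kodaira dimension $-\infty$. On the two remaining classes there is no fibration over an elliptic curve, even with fibres other than tori.

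\begin{proposition}
No complex structure on a nilmanifold with Lie algebra $\g_1$ or $\g_2$ admits a holomorphic submersion onto an elliptic curve.
\end{proposition}

\begin{proof}
Suppose there is one. We may assume that its fibres $S$ are connected. Since $b_1(\Gamma)=2$, they are aspherical with fundamental group $\Gamma\cap[G,G]$. By Nomizu's theorem \cite{No}, their cohomology is that of $[\g,\g]$, on which
\[ de^3=de^4=de^5=0,\qquad de^6=e^3\wedge e^4 . \]
So $b_1(S)=3$, and the kernel of the cup product $\bigwedge^2H^1(S)\to H^2(S)$ is spanned by $e^3\wedge e^4$.

On a compact complex surface with $b_1=3$, the holomorphic $1$-forms are the multiples of a closed form $\omega$, and $[\omega],[\bar\omega]$ are independent. Moreover the intersection form is negative definite on real $(1,1)$-classes \cite[\S IV.2]{BHPV}. The class $[i\omega\wedge\bar\omega]$ has square zero, so it vanishes. Hence $[\omega]$ is proportional to $e^3+\tau e^4$ with $\tau\notin\R$.

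By Grauert's theorem, $\tau$ is a holomorphic function on the universal cover $\C$ of the base. By Liouville's theorem it is constant. But $de^4=e^1\wedge e^3$ on $\g$, so the monodromy acts on the span of $e^3,e^4$ by a nontrivial real unipotent group. Such a group preserves no non-real line, which is a contradiction.
\end{proof}

\section{Applications to manifolds with trivial canonical bundle}\label{S:CY}

By \eqref{eq:K}, our canonical bundles are pulled back from negative line bundles on the base. Ramification can cancel this negativity. Fei uses the same device for twistor spaces of hyperk\"ahler manifolds in \cite{Fe}.

\begin{theorem}\label{thm:CY}
Let $X\to B$ be a torus bundle as in Theorem \ref{thm:main}, or a bundle $M\times T^l\to B$ as in Theorem \ref{thm:stable} with $\dim B>0$. There is a connected branched double cover $q:B'\to B$ such that the torus bundle $q^*X\to B'$ has a complex structure with holomorphically trivial canonical bundle. The two bundles have the same monodromy group.
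\end{theorem}

\begin{proof}
In both cases we can choose a fibred structure for which $\mathcal L=\det W\otimes K_B^{-1}$ is very ample. Let $q$ be the double cover defined by a smooth divisor in $|\mathcal L^2|$. Then
\[ K_{B'}=q^*(K_B\otimes\mathcal L)=\det q^*W. \]
The fibre product $B'\times_BX$ has a fibred complex structure with period map $q^*\Pi$, so its canonical bundle is trivial by \eqref{eq:K}. A ramified double cover does not factor through a nontrivial unramified cover. Hence $\pi_1(B')\to\pi_1(B)$ is onto, and the monodromy group is unchanged.
\end{proof}

Thus the manifolds in Corollary \ref{cor:solv}, and the fourteen classes in the proof of Theorem \ref{thm:six}, have double covers with trivial canonical bundle that are branched along finitely many tori.

\begin{corollary}
Let $k\geq2$. Every finitely generated subgroup of $\SL(2k,\Z)$ is the monodromy group of a holomorphic submersion onto a curve whose fibres are complex tori and whose total space is a compact aspherical $(k+1)$-fold with trivial canonical bundle.
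\end{corollary}

\begin{proof}
A finitely generated group is a quotient of a surface group, so it is the monodromy group of a torus bundle over a closed oriented surface. Apply Theorem \ref{thm:CY}. We may take the surface of positive genus, and then the total space is aspherical.
\end{proof}

\begin{remark}
We do not know whether Theorem \ref{thm:canonical} holds for complex structures that are not fibred. For tori this is the problem studied in \cite{COP}. We also do not know whether Corollary \ref{cor:metabelian} holds for every solvmanifold.
\end{remark}

\end{document}
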